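\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\conv}{conv}
\newcommand{\nbd}[2]{\mathcal{N}_{#2}(#1)}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}

\begin{document}

\title[Convex cores in $\CAT(0)$ groups]{Convex cores for quasiconvex and Morse subgroups of $\CAT(0)$ groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a hyperbolic group acts geometrically on a $\CAT(0)$ space, then each quasiconvex subgroup acts cocompactly on a convex subspace. The same holds for every Morse subgroup of an arbitrary $\CAT(0)$ group. In particular, quasiconvex subgroups of $\CAT(-1)$ groups are $\CAT(-1)$, and peripheral subgroups of relatively hyperbolic $\CAT(0)$ groups are $\CAT(0)$.

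Combining this result with the cutting argument of Hruska--Ruane, we characterize the subgroups of a relatively hyperbolic $\CAT(0)$ group that have a cocompact convex core. In the presence of isolated flats they are exactly the undistorted subgroups.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:Introduction}

Much of the theory of hyperbolic groups comes from replacing a notion of classical geometry by a coarse version of it. Convex cocompact Kleinian groups, for instance, are the model for quasiconvex subgroups. When a group acts on a $\CAT(0)$ space, both the classical and the coarse notions make sense, and one would like to know whether they agree.

Suppose $G$ acts geometrically on a $\CAT(0)$ space $X$. A subgroup $H\le G$ is \emph{convex} if it acts cocompactly on some nonempty closed convex subspace of $X$, called a \emph{convex core} for $H$. A convex subgroup is itself a $\CAT(0)$ group. The subject of this article is the following problem: \emph{if $G$ is hyperbolic, must every quasiconvex subgroup have a convex core?} Quasiconvexity says that joining the points of an orbit by geodesics does not lead far from the orbit. The convex hull is obtained by repeating this operation infinitely often, and the errors might accumulate.

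The answer is known to be positive for two main kinds of space. For Hadamard manifolds of pinched negative curvature it follows from work of Anderson \cite{And83} and Bowditch \cite{Bow94}. Their method needs the lower curvature bound, and Ancona showed that convex hulls can be uncontrolled without one \cite{Anc94}. For $\CAT(0)$ cube complexes it is a theorem of Haglund \cite{Hag08} and of Sageev--Wise \cite{SW15}, proved using hyperplanes. Sageev--Wise also treat full relatively quasiconvex subgroups, and Genevois treats Morse subgroups of cubulated groups \cite{Gen19}.

In an arbitrary $\CAT(0)$ space, the known convex subgroups come mostly from algebra. They include virtually abelian subgroups and centralizers \cite{BH99}, and intersections of two convex subgroups \cite{Swe99}. The Convex Splitting Theorem of Hruska--Ruane adds the vertex groups of any splitting whose edge groups are convex \cite[Thm.~1.3]{HR21}. None of these results applies to a general quasiconvex subgroup (compare the introduction of \cite{SW15}). To our knowledge the problem has been open even when $X$ is $\CAT(-1)$, and even in the weak form that asks whether $H$ is a $\CAT(0)$ group.

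Our main theorem solves the problem, and does not require $G$ to be hyperbolic. A subgroup is \emph{Morse} if quasigeodesics with endpoints in it stay within a distance of it that depends only on the quasigeodesic constants. In a hyperbolic group, Morse and quasiconvex subgroups are the same.

\begin{thm}[Convex cores]
\label{thm:Main}
Let $G$ act geometrically on a $\CAT(0)$ space $X$. Every Morse subgroup of $G$ is convex. In particular, if $G$ is hyperbolic, then a subgroup is convex if and only if it is quasiconvex.
\end{thm}

\begin{cor}
\label{cor:Inherit}
\begin{enumerate}
\item Quasiconvex subgroups of hyperbolic $\CAT(0)$ groups are $\CAT(0)$. Quasiconvex subgroups of $\CAT(-1)$ groups are $\CAT(-1)$.
\item If a $\CAT(0)$ group is relatively hyperbolic, then its peripheral subgroups are $\CAT(0)$. More generally, so is every hyperbolically embedded subgroup of a $\CAT(0)$ group.
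\end{enumerate}
\end{cor}

A relatively quasiconvex subgroup need not be Morse, since it may meet a peripheral subgroup in an infinite subgroup of infinite index. We show that these intersections are the only possible obstruction to convexity.

\begin{thm}[Relative convex cores]
\label{thm:Relative}
Let $G$ act geometrically on a $\CAT(0)$ space $X$, and suppose $G$ is hyperbolic relative to $P_1,\dots,P_k$. A subgroup $H\le G$ is convex if and only if
\begin{enumerate}
\item $H$ is relatively quasiconvex, and
\item $H\cap gP_ig^{-1}$ is convex for every $g\in G$ and every $i$.
\end{enumerate}
\end{thm}

\begin{cor}[Isolated flats]
\label{cor:IsolatedFlats}
Let $G$ act geometrically on a $\CAT(0)$ space with isolated flats. A finitely generated subgroup is convex if and only if it is undistorted. Such a subgroup is again a $\CAT(0)$ group with isolated flats.
\end{cor}

Undistorted subgroups in this setting were known to have quasiconvex orbits \cite{Hru05,HK05}. Convexity was proved for the vertex groups of peripheral splittings in \cite[Thm.~7.7]{HR21}.

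Behind these results is a statement about metric spaces. It extends the theorem of Anderson and Bowditch by replacing both pinching bounds with coarse hypotheses.

\begin{thm}[Convex hulls]
\label{thm:Hulls}
Let $X$ be a complete $\CAT(0)$ space with $\delta$--slim triangles, in which each ball of radius $2$ can be covered by $N$ balls of radius $1$. Then the convex hull of any $k$--quasiconvex set $Q\subseteq X$ lies in the $R$--neighborhood of $Q$, where $R$ depends only on $\delta$, $k$ and $N$.
\end{thm}

We do not settle whether, in an arbitrary $\CAT(0)$ group, every subgroup with quasiconvex orbits is convex.

\subsection{Methods of proof}

One of our tools is the way Hruska--Ruane prove their Convex Splitting Theorem. They take a cocompact piece of $X$ and examine the excursions that a geodesic makes outside it. Each excursion begins and ends on a single wall, so it is trapped by the convex hull of that wall. Thus the shape of the piece itself is irrelevant, and convexity only has to be supplied on the outside. In their setting it is supplied by the edge groups. We use this scheme for Theorem~\ref{thm:Relative}.

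For Theorem~\ref{thm:Main} there are no walls, and we trap the excursions with a function. If $Q$ is an orbit of $H$, put
\[
   Z(x)=\sum_{q\in Q} e^{-\beta\, d(x,q)^2}.
\]
The function $-\log Z$ is a soft minimum of the functions $\beta\,d(\cdot,q)^2$, a familiar device in convex analysis. Along a geodesic, its second derivative is formally a mean minus a variance. The $\CAT(0)$ inequality makes the mean at least $2\beta$. Reshetnyak's four point inequality bounds the variance by $4\beta^2$ times the mean square spread of the points $q$ that dominate the sum. Far from a Morse set this spread is bounded by a constant \emph{independent of $\beta$}. So for small $\beta$ the mean is the larger term, and a geodesic cannot make an excursion outside a large superlevel set of $Z$. We need no information about $Z$ near $Q$, and no lower curvature bound.

For Theorem~\ref{thm:Relative}, we attach to the orbit of $H$ the peripheral subspaces along which it runs. The result is a Morse set, so its convex hull is controlled by the first step. This hull consists of a cocompact piece together with disjoint peripheral regions, each attached along a wall. We then cut off the peripheral regions by the argument of Hruska--Ruane.

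\subsection{Organization of the paper}

Section~\ref{sec:Examples} illustrates the hypotheses, and Section~\ref{sec:Convexity} collects facts about $\CAT(0)$ spaces. Section~\ref{sec:Gates} isolates the property of Morse sets that we use. The main estimate is proved in Section~\ref{sec:Hull}, and Theorems \ref{thm:Main} and~\ref{thm:Hulls} are deduced in Section~\ref{sec:Cores}. Section~\ref{sec:Cutting} contains the cutting argument, which is applied in Section~\ref{sec:Relative} to prove Theorem~\ref{thm:Relative}.

\section{Examples without convex cores}
\label{sec:Examples}

The two known examples in this section show that some hypothesis on the subset, and some hypothesis on growth, are both needed.

\begin{exmp}[An undistorted subgroup]
This example is in the spirit of Bowers--Ruane \cite{BR96}. Let $F=\langle a,b\rangle$ be free with Cayley tree $T$, and let $G=F\times\Z$ act on $T\times\R$. Define $\phi\colon F\to\Z$ by $\phi(a)=1$ and $\phi(b)=0$. The graph $H$ of $\phi$ is an undistorted subgroup. The geodesic from $(1,0)$ to $(a^nb^n,n)$ has midpoint $(a^n,n/2)$. Since $\phi$ is $1$--Lipschitz, this point is at distance at least $n/4$ from the orbit of $(1,0)$. Hence $H$ is not convex.

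The group $G*\Z$ is hyperbolic relative to $G$, and it acts geometrically on a tree of copies of $T\times\R$ joined by segments. In this group $H$ is relatively quasiconvex but not convex. So condition~(2) of Theorem~\ref{thm:Relative} does not follow from condition~(1).
\end{exmp}

\begin{exmp}[Unbounded geometry]
Ancona constructs a Hadamard $3$--manifold of curvature at most $-1$ with a point at infinity, each of whose neighborhoods has the entire manifold as its closed convex hull \cite{Anc94}. A narrow cone about this point is quasiconvex and is not coarsely dense. So the covering hypothesis in Theorem~\ref{thm:Hulls} cannot be dropped.
\end{exmp}

\section{Convexity in $\CAT(0)$ spaces}
\label{sec:Convexity}

In this section we fix notation and record two inequalities and two facts about cocompact actions. Our general reference is \cite{BH99}.

All $\CAT(0)$ spaces are assumed complete. A \emph{geometric} action is a proper, cocompact, isometric action on a proper space. We write $\nbd{Q}{r}$ for the closed $r$--neighborhood of $Q$ and $\conv(Q)$ for its closed convex hull. Recall that $\nbd{Y}{r}$ is convex whenever $Y$ is convex, and that the nearest point projection $\pi_Y$ to a closed convex set is $1$--Lipschitz.

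Part~(2) of the next lemma is due to Reshetnyak. Berg--Nikolaev interpret it as a Cauchy--Schwarz inequality \cite{BN08}.

\begin{lem}
\label{lem:Inequalities}
Let $c$ be a unit speed geodesic in a $\CAT(0)$ space $X$. For $q\in X$ put $u_q(t)=d\bigl(c(t),q\bigr)^2$.
\begin{enumerate}
\item The function $u_q(t)-t^2$ is convex.
\item For all $p,q\in X$, the function $u_q-u_p$ is $2d(p,q)$--Lipschitz.
\end{enumerate}
\end{lem}

\begin{proof}
In the Euclidean plane $u_q(t)-t^2$ is affine, so (1) is a restatement of the $\CAT(0)$ inequality.

For (2), let $x,y$ be points of $c$. By \cite[II.1.11]{BH99} there is a planar quadrilateral $\bar x\,\bar y\,\bar q\,\bar p$ with the same four side lengths as $x\,y\,q\,p$ and with diagonals at least as long. Therefore
\begin{align*}
 d(x,q)^2+d(y,p)^2-d(x,p)^2-d(y,q)^2
   &\le 2\langle \bar x-\bar y,\ \bar p-\bar q\rangle\\
   &\le 2\,d(x,y)\,d(p,q).
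\end{align*}
Exchanging $x$ and $y$ gives the opposite bound.
\end{proof}

\begin{lem}
\label{lem:HullCocompact}
Let $G$ act geometrically on a $\CAT(0)$ space $X$, and let $K\le G$ be convex. If $E\subseteq X$ is $K$--invariant and lies in a bounded neighborhood of a $K$--orbit, then $K$ acts cocompactly on $\conv(E)$.
\end{lem}

\begin{proof}
If $Y$ is a convex core for $K$, then $E\subseteq\nbd{Y}{r}$ for some $r$. This neighborhood is closed, convex and $K$--cocompact, and $\conv(E)$ is a closed invariant subset of it.
\end{proof}

The last lemma is a variant of the pigeonhole principle in \cite[Prop.~7.2]{HR21}. A family of sets is \emph{locally finite} if each compact set meets only finitely many members.

\begin{lem}
\label{lem:Pigeonhole}
Let $H$ act by isometries on $X$, and cocompactly on a closed invariant set $B$. Let $\{D_i\}$ be a locally finite family of closed sets, indexed equivariantly by an $H$--set. Then the indices $i$ with $B\cap D_i\neq\varnothing$ lie in finitely many orbits, and $\Stab_H(i)$ acts cocompactly on $B\cap D_i$.
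\end{lem}

\begin{proof}
Write $B=HK$ with $K$ compact, and let $J$ be the finite set of indices $j$ such that $D_j$ meets $K$. If $hk\in D_i$ with $k\in K$, then $h^{-1}i\in J$. This proves the first claim. It also shows that for fixed $i$ the elements $h$ that occur lie in finitely many cosets $\Stab_H(i)h_1,\dots,\Stab_H(i)h_n$. So the $\Stab_H(i)$--translates of $h_1K\cup\dots\cup h_nK$ cover the closed set $B\cap D_i$.
\end{proof}

\section{Gates and Morse subsets}
\label{sec:Gates}

The goal of this section is to show that the sets we care about have the following property. For flats in a space with isolated flats it appears as \cite[Thm.~5.6]{HR21}. It is a standard consequence of strong contraction, and we include the short proofs.

\begin{defn}[Gates]
A nonempty set $Q\subseteq X$ is \emph{$\kappa$--gated} if for each $x\in X$ there is a point $p\in Q$, called a \emph{gate} for $x$, such that $[x,q]$ passes within $\kappa$ of $p$ for every $q\in Q$.
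\end{defn}

If $p$ is a gate for $x$, the triangle inequality gives
\begin{equation}
\label{eq:Gate}
   d(x,q)\ \ge\ d(x,p)+d(p,q)-2\kappa \qquad\text{for all } q\in Q.
\end{equation}

A set $Q$ is \emph{$k$--quasiconvex} if all geodesics with endpoints in $Q$ lie in $\nbd{Q}{k}$.

\begin{lem}
\label{lem:HyperbolicGate}
If $X$ has $\delta$--slim triangles, then each nonempty $k$--quasiconvex set $Q$ is $(k+2\delta+2)$--gated.
\end{lem}

\begin{proof}
Given $x$, choose $p\in Q$ with $d(x,p)\le d(x,Q)+1$. Put $t=k+\delta+2$. If $d(x,p)\le t$, then $p$ is a gate. Otherwise let $y\in[p,x]$ be at distance $t$ from $p$. Then $d(y,Q)\ge t-1>k+\delta$. For $q\in Q$ it follows that $y$ is not within $\delta$ of $[p,q]$, so it is within $\delta$ of $[x,q]$.
\end{proof}

A \emph{$\lambda$--quasigeodesic} is a path that is a $(\lambda,\lambda)$--quasi-isometric embedding of an interval. As usual, there is no loss in taking such paths to be continuous. A set $Q$ is \emph{Morse} if for each $\lambda$ there is $M$ such that every $\lambda$--quasigeodesic with endpoints in $Q$ lies in $\nbd{Q}{M}$. This property is preserved by quasi-isometries. The same conclusion then holds for endpoints within $r$ of $Q$, with $M$ depending also on $r$.

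\begin{thm}[Cashen \cite{Cas20}]
\label{thm:Cashen}
Let $Q$ be a closed Morse subset of a proper $\CAT(0)$ space. Then $Q$ is strongly contracting. That is, there is $C>0$ such that whenever $d(x,y)\le d(x,Q)$, each point of $Q$ nearest to $x$ is within $C$ of each point of $Q$ nearest to $y$.
\end{thm}

\begin{lem}
\label{lem:MorseGate}
Every nonempty closed Morse subset $Q$ of a proper $\CAT(0)$ space is $\kappa$--gated for some $\kappa$.
\end{lem}

\begin{proof}
Let $C$ be given by Theorem~\ref{thm:Cashen}, and let $p\in Q$ be nearest to $x$. We show that $[x,q]$ passes within $8C$ of $p$ for each $q\in Q$. We may assume $d(x,Q)>2C$. Let $z$ be the first point of $[x,q]$ with $d(z,Q)=2C$.

Put $x_0=x$. If $x_i\ne z$, let $x_{i+1}$ be the point of $[x_i,z]$ at distance $\min\{d(x_i,Q),\,d(x_i,z)\}$ from $x_i$. Every step but the last has length $d(x_i,Q)\ge 2C$, so $x_n=z$ for some $n$. Nearest points move by at most $C$ at each step, and therefore $d(p,z)\le (n+2)C$. If $n\ge2$, then
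\[
   d(x,Q)+2C(n-2)\ \le\ d(x,z)\ \le\ d(x,Q)+(n+2)C.
\]
Hence $n\le6$ and $d(p,z)\le 8C$.
\end{proof}

\section{The convex hull of a gated set}
\label{sec:Hull}

In this section we prove the main estimate. Say that $Q$ has \emph{growth at most $a$}, where $a\ge1$, if for all $p\in Q$ and $t\ge0$ at most $a^{t+1}$ points of $Q$ lie within distance $t$ of $p$. Only $Q$ is subject to this condition, and $X$ need not be proper.

\begin{thm}
\label{thm:Gated}
Let $X$ be a $\CAT(0)$ space, and let $Q\subseteq X$ be $\kappa$--gated with growth at most $a$. Then $\conv(Q)\subseteq\nbd{Q}{R}$, where $R$ depends only on $\kappa$ and $a$.
\end{thm}

The proof depends on three lemmas, for which we fix the following notation. Put
\[
   m=(2\kappa+1)^2+1, \qquad \beta=\frac1{4m}, \qquad
   Z(x)=\sum_{q\in Q}e^{-\beta\,d(x,q)^2}.
\]
By the growth condition the series converges uniformly on bounded sets. So $Z$ is positive and continuous. Each $x\in X$ determines a probability measure on $Q$, given by
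\[
   \mu_x(q)=e^{-\beta\,d(x,q)^2}\big/Z(x).
\]

The first lemma says that when $x$ is far from $Q$, this measure concentrates near a gate.

\begin{lem}
\label{lem:Concentration}
There is $r_0>0$, depending only on $\kappa$ and $a$, such that if $d(x,Q)\ge r_0$ and $p$ is a gate for $x$, then
\[
   \sum_{q\in Q}\mu_x(q)\,d(p,q)^2\ \le\ m.
\]
\end{lem}

\begin{proof}
The points with $d(p,q)\le 2\kappa+1$ contribute at most $(2\kappa+1)^2$. For each integer $j\ge1$, let $Q_j$ be the set of $q\in Q$ with
\[
   j<d(p,q)-2\kappa\le j+1.
\]
It has at most $a^{2\kappa+j+2}$ elements.

Put $r=d(x,Q)$, so that $r\le d(x,p)$. For $q\in Q_j$, inequality~\eqref{eq:Gate} gives $d(x,q)\ge d(x,p)+j$, and hence
\[
   d(x,q)^2-d(x,p)^2\ \ge\ 2rj.
\]
Since $Z(x)\ge e^{-\beta d(x,p)^2}$, it follows that $\mu_x(q)\le e^{-2\beta rj}$. Thus the sets $Q_j$ together contribute at most
\[
   \sum_{j\ge1}a^{2\kappa+j+2}\,(2\kappa+j+1)^2\,e^{-2\beta rj}.
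\]
This expression depends only on $\kappa$, $a$ and $r$, and it tends to $0$ as $r\to\infty$. Choose $r_0$ so that it is at most $1$ for all $r\ge r_0$.
\end{proof}

The next lemma is the one that controls excursions.

\begin{lem}[Minimum principle]
\label{lem:Minimum}
Let $c\colon(-\eta,\eta)\to X$ be a unit speed geodesic, and suppose $x=c(0)$ satisfies $d(x,Q)\ge r_0$. Then
\[
   Z\bigl(c(t)\bigr)\,Z\bigl(c(-t)\bigr)<Z(x)^2
\]
for all sufficiently small $t>0$. In particular, $Z\circ c$ does not have a local minimum at $0$.
\end{lem}

\begin{proof}
Let $u_q(t)=d\bigl(c(t),q\bigr)^2$. By Lemma~\ref{lem:Inequalities}(1), the function $u_q$ has a finite right derivative $s_q$ at $0$, and
\begin{equation}
\label{eq:Support}
   u_q(t)\ \ge\ u_q(0)+s_qt+t^2 \qquad\text{for all } t\in(-\eta,\eta).
\end{equation}
Let $p$ be a gate for $x$. By Lemma~\ref{lem:Inequalities}(2) we have $|s_q-s_p|\le 2d(p,q)$.

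Regard $V(q)=\beta(s_q-s_p)$ as a random variable on $(Q,\mu_x)$. Lemma~\ref{lem:Concentration} and the choice of $\beta$ give
\begin{equation}
\label{eq:Variance}
   \E[V^2]\ \le\ 4\beta^2m\ =\ \beta.
\end{equation}
The weights $\mu_x(q)$ decay like a Gaussian in $d(p,q)$, while $Q$ grows at most exponentially and $|V(q)|\le 2\beta\,d(p,q)$. Therefore $\varphi(t)=\E[e^{tV}]$ is finite for all real $t$. Hence it is analytic, and
\[
   \varphi(t)\varphi(-t)=1+\bigl(\E[V^2]-\E[V]^2\bigr)t^2+O(t^4).
\]

By \eqref{eq:Support}, for either sign of $t$ we have
\[
   \frac{Z(c(t))}{Z(x)}
   =\sum_{q\in Q}\mu_x(q)\,e^{-\beta(u_q(t)-u_q(0))}
   \ \le\ e^{-\beta t^2-\beta s_pt}\,\varphi(-t).
\]
Multiply the inequalities for $t$ and $-t$. The terms involving $s_p$ cancel, and \eqref{eq:Variance} gives
\[
   \frac{Z(c(t))\,Z(c(-t))}{Z(x)^2}
   \ \le\ e^{-2\beta t^2}\bigl(1+\beta t^2+O(t^4)\bigr)
   \ =\ 1-\beta t^2+O(t^4).
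\]
The right side is less than $1$ for small $t>0$.
\end{proof}

\begin{lem}
\label{lem:Decay}
There is $B\ge1$, depending only on $\kappa$ and $a$, such that for all $x\in X$,
\[
   e^{-\beta\,d(x,Q)^2}\ \le\ Z(x)\ \le\ B\,e^{-\beta\,d(x,Q)^2/2}.
\]
\end{lem}

\begin{proof}
The lower bound is immediate. For the upper bound, let $p$ be a gate for $x$ and put $\ell_q=\max\{0,\,d(p,q)-2\kappa\}$. By \eqref{eq:Gate} we have $d(x,q)\ge \ell_q$, so
\[
   d(x,q)^2\ \ge\ \tfrac12\,d(x,Q)^2+\tfrac12\,\ell_q^2.
\]
The growth condition bounds $\sum_q e^{-\beta\ell_q^2/2}$ in terms of $\kappa$ and $a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Gated}]
Consider the closed set
\[
   Y=\bigl\{\,x\in X \bigm| Z(x)\ge e^{-\beta r_0^2}\,\bigr\}.
\]
By Lemma~\ref{lem:Decay},
\[
   \nbd{Q}{r_0}\subseteq Y\subseteq\nbd{Q}{R},
   \qquad\text{where } R^2=2r_0^2+\frac{2\log B}{\beta}.
\]
It remains to see that $Y$ is convex. Suppose a geodesic segment with endpoints in $Y$ leaves $Y$. Then the minimum of $Z$ on the segment is attained at a point $x\notin Y$. This point is interior to the segment and satisfies $d(x,Q)>r_0$, contradicting Lemma~\ref{lem:Minimum}.
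\end{proof}

\section{Convex cores for Morse subgroups}
\label{sec:Cores}

We now combine Theorem~\ref{thm:Gated} with the results of Section~\ref{sec:Gates}. The first step is to move the growth condition from the subset to the ambient space.

\begin{prop}
\label{prop:BoundedGeometry}
Let $X$ be a $\CAT(0)$ space in which each ball of radius $2$ can be covered by $N$ balls of radius $1$. If $Q$ is $\kappa$--gated, then $\conv(Q)\subseteq\nbd{Q}{R}$, where $R$ depends only on $\kappa$ and $N$.
\end{prop}

\begin{proof}
Let $Q'\subseteq Q$ be a maximal subset whose points are at pairwise distances greater than $2$. Each point of $Q$ is within $2$ of $Q'$, so $Q'$ is $(\kappa+2)$--gated.

Since $X$ is geodesic, induction shows that a ball of integer radius $n\ge1$ is covered by $N^{n-1}$ balls of radius $1$. Each of these contains at most one point of $Q'$. Thus $Q'$ has growth at most $N$. Finally, $\conv(Q)$ lies in the convex set $\nbd{\conv(Q')}{2}$, and Theorem~\ref{thm:Gated} applies to $Q'$.
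\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Hulls}]
Combine Lemma~\ref{lem:HyperbolicGate} and Proposition~\ref{prop:BoundedGeometry}.
\end{proof}

A space with a geometric group action satisfies the covering hypothesis for some $N$. So Lemma~\ref{lem:MorseGate} and Proposition~\ref{prop:BoundedGeometry} give the following.

\begin{cor}
\label{cor:MorseHull}
Let $X$ be a $\CAT(0)$ space that admits a geometric group action. The convex hull of each closed Morse subset $Q$ lies in a bounded neighborhood of $Q$. \qed
\end{cor}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Let $H\le G$ be Morse and let $o\in X$. The orbit map $G\to X$ is a quasi-isometry, so $Ho$ is a closed Morse subset of $X$. By Corollary~\ref{cor:MorseHull}, the $H$--invariant set $\conv(Ho)$ lies in a bounded neighborhood of $Ho$. As $X$ is proper, $H$ acts cocompactly on it.

Conversely, a convex subgroup is finitely generated and undistorted by the \v{S}varc--Milnor lemma. If $G$ is hyperbolic, such a subgroup is quasiconvex.
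\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Inherit}]
A closed convex subspace inherits any upper curvature bound. Peripheral subgroups are Morse by \cite[Lem.~4.15]{DS05}, and hyperbolically embedded subgroups of finitely generated groups are Morse by \cite{Sis16}.
\end{proof}

When the subset is an orbit, no local finiteness of $X$ is needed at all.

\begin{cor}
Let a finitely generated group $H$ act by isometries on a Gromov hyperbolic $\CAT(0)$ space, not necessarily proper. If an orbit map is a quasi-isometric embedding, then $H$ acts coboundedly on a nonempty closed convex subspace.
\end{cor}

\begin{proof}
The orbit is quasiconvex by the Morse lemma. It has growth at most $a$ for some $a$, because $H$ is finitely generated. Apply Lemma~\ref{lem:HyperbolicGate} and Theorem~\ref{thm:Gated}.
\end{proof}

\begin{rem}
Corollary~\ref{cor:Inherit} shows that the failure to be $\CAT(0)$ passes from a quasiconvex subgroup to an ambient hyperbolic group. A recent preprint announces a hyperbolic group with a finite classifying space and no geometric $\CAT(0)$ action \cite{OAI26}. The hyperbolic reflection group trick of Avramidi--Okun--Schreve \cite{AOS24} makes such a group a retract of the fundamental group of a closed aspherical manifold, and this larger group is again hyperbolic. Retracts are quasiconvex. So, granting \cite{OAI26}, there is a closed aspherical manifold whose fundamental group is hyperbolic and not $\CAT(0)$. Nothing else in this paper depends on that preprint.
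\end{rem}

\section{Cutting a convex set along walls}
\label{sec:Cutting}

The next proposition is the geometric argument in the proof of \cite[Thm.~1.3]{HR21}, stated without reference to a splitting. The sets $V_i\cap Y_0$ play the role of the walls.

\begin{prop}[Cutting]
\label{prop:Cutting}
Let $Y$ be a closed convex subset of a proper $\CAT(0)$ space. Suppose $Y=Y_0\cup\bigcup_i V_i$, where $Y_0$ is closed, $\{V_i\}$ is a locally finite family of closed convex sets, and $V_i\cap V_j\subseteq Y_0$ whenever $i\neq j$. Put $K_i=\conv(V_i\cap Y_0)$. Then
\[
   Y'=Y_0\cup\bigcup_iK_i
\]
is closed and convex.
\end{prop}

\begin{proof}
Since $K_i\subseteq V_i$, the set $Y'$ is a locally finite union of closed sets, so it is closed. The sets $V_i-Y_0$ form a locally finite partition of $Y-Y_0$ into relatively closed sets. Hence each connected subset of $Y-Y_0$ lies in one of them.

Let $x,y\in Y'$, so that $[x,y]\subseteq Y$. Let $J$ be a component of $[x,y]-Y_0$. Then $J\subseteq V_i-Y_0$ for some $i$. Let $z$ be an endpoint of the closure of $J$, and note that $z\in V_i$. If $z\in Y_0$, then $z\in K_i$. Otherwise $z$ is $x$ or $y$, so $z\in K_j-Y_0$ for some $j$. This forces $j=i$.

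Thus both ends of $J$ lie in the convex set $K_i$, and $J\subseteq K_i$. It follows that $[x,y]\subseteq Y'$.
\end{proof}

\section{Relatively quasiconvex subgroups}
\label{sec:Relative}

In this section we prove Theorem~\ref{thm:Relative}. After recalling some facts about relative hyperbolicity, we enlarge an orbit of $H$ to a Morse set in Proposition~\ref{prop:Saturation}. We then apply Proposition~\ref{prop:Cutting} to its convex hull.

Let $G$, $X$ and $P_1,\dots,P_k$ be as in the theorem, and fix $o\in X$. Finite peripheral subgroups may be discarded, so we assume each $P_i$ is infinite. Fix a word metric on $G$. The \emph{relative Cayley graph} is obtained from the Cayley graph by adding an edge between any two elements of the same coset $gP_i$. A subgroup $H$ is \emph{relatively quasiconvex} if the vertices of all geodesics in this graph with endpoints in $H$ lie within a bounded distance of $H$ in the word metric \cite{Osi06,Hru10}.

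Each $P_i$ is Morse, so it has a convex core $C_i$ by Theorem~\ref{thm:Main}. Let $\C$ be the family of sets $gC_i$, indexed by the cosets $gP_i$. It is locally finite, and the stabilizer of $gC_i$ is $gP_ig^{-1}$. The Hausdorff distance from $gC_i$ to $gP_io$ is uniformly bounded. Hence the following standard facts apply to $\C$.

\begin{thm}
\label{thm:Facts}
\begin{enumerate}
\item \cite[Thm.~4.1, Lem.~4.15]{DS05} The members of $\C$ are uniformly Morse. For each $r$, the sets $\nbd{C}{r}\cap\nbd{C'}{r}$ with $C\ne C'$ in $\C$ have uniformly bounded diameter.
\item \cite{Sis13} The sets $\pi_C(C')$ with $C\ne C'$ in $\C$ have uniformly bounded diameter. Each $\lambda$--quasigeodesic from a point $x$ to a point of $C\in\C$ passes within a distance of $\pi_C(x)$ that depends only on $\lambda$.
\item \cite[Lem.~8.8]{Hru10} If $v$ is a vertex of a geodesic from $g$ to $g'$ in the relative Cayley graph, then each $\lambda$--quasigeodesic in $X$ from $go$ to $g'o$ passes within a distance of $vo$ that depends only on $\lambda$.
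\item \cite[Thms.~1.5, 9.1]{Hru10} Finitely generated undistorted subgroups are relatively quasiconvex. If $H$ is relatively quasiconvex, then the infinite groups $H\cap gP_ig^{-1}$ fall into finitely many $H$--conjugacy classes, and $H$ is hyperbolic relative to representatives of these classes.
\end{enumerate}
\end{thm}

Fix a relatively quasiconvex subgroup $H$. Put
\[
   O=Ho,\qquad
   \A=\{\,A\in\C \mid \Stab_H(A)\text{ is infinite}\,\},\qquad
   S=O\cup\bigcup_{A\in\A}A.
\]
By Theorem~\ref{thm:Facts}(1), an infinite subgroup stabilizes at most one member of $\C$. So part~(4) implies that $\A$ consists of finitely many $H$--orbits. In particular there is $\nu$ such that each $A\in\A$ meets $\nbd{O}{\nu}$.

\begin{lem}
\label{lem:Subpaths}
For all $\lambda$ and $r$ there is $D$ with the following property. Each $\lambda$--quasigeodesic $\gamma$ with endpoints in $\nbd{O}{r}$ is a union of subpaths. The two endpoints of each subpath lie in $\nbd{O}{D}$, and either they are within $D$ of each other or they both lie in $\nbd{C}{D}$ for some $C\in\C$.
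\end{lem}

\begin{proof}
Choose $h,h'\in H$ such that $ho$ and $h'o$ are within $r$ of the ends of $\gamma$. Let $h=v_0,\dots,v_n=h'$ be the vertices of a geodesic in the relative Cayley graph. If $h=h'$ the claim is clear, so assume $n\ge1$. The points $v_jo$ are uniformly close to $O$. Two consecutive vertices either differ by a generator or lie in a common peripheral coset.

Extend $\gamma$ to $ho$ and $h'o$ by short geodesics, and apply Theorem~\ref{thm:Facts}(3). We obtain parameters $t_j$ with $\gamma(t_j)$ uniformly close to $v_jo$, where $t_0$ and $t_n$ are the ends of the domain of $\gamma$. In whatever order the $t_j$ occur, the intervals between $t_{j-1}$ and $t_j$ cover the domain. The corresponding subpaths are as required.
\end{proof}

\begin{lem}
\label{lem:Projections}
There is $D_1$ such that for all distinct $A,B\in\A$, the sets $\pi_A(O)$ and $\pi_A(B)$ lie in $\nbd{O}{D_1}$.
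\end{lem}

\begin{proof}
Let $y\in O$, and choose $x\in A\cap\nbd{O}{\nu}$. By Theorem~\ref{thm:Facts}(2), the geodesic $[y,x]$ contains a point $z$ within a uniform distance $\delta$ of $\pi_A(y)$. Lemma~\ref{lem:Subpaths} gives a subsegment $[z_1,z_2]$ containing $z$, with $z_1$ the end closer to $y$ and with $z_1,z_2\in\nbd{O}{D}$. It suffices to show that $z$ is uniformly close to $z_1$ or to $z_2$.

This is clear if $d(z_1,z_2)\le D$. Otherwise $z_1,z_2\in\nbd{C}{D}$ for some $C\in\C$. If $C=A$, then $d(y,z_1)\ge d(y,A)-D$ and $d(y,z)\le d(y,A)+\delta$. Hence $d(z_1,z)\le D+\delta$. If $C\neq A$, then convexity gives
\[
   [z,z_2]\subseteq\nbd{A}{\delta}\cap\nbd{C}{D}.
\]
So $d(z,z_2)$ is bounded by Theorem~\ref{thm:Facts}(1). This proves the claim for $\pi_A(O)$.

The set $B$ meets $\nbd{O}{\nu}$, and $\pi_A$ is $1$--Lipschitz, so $\pi_A(B)$ comes within $\nu$ of $\pi_A(O)$. It has uniformly bounded diameter by Theorem~\ref{thm:Facts}(2).
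\end{proof}

\begin{prop}
\label{prop:Saturation}
The set $S$ is closed and Morse.
\end{prop}

\begin{proof}
The set $S$ is closed because $\C$ is locally finite. Let $\gamma$ be a $\lambda$--quasigeodesic with endpoints $x,y\in S$. In this proof, \emph{near} means within a distance that depends on $\lambda$ but not on $\gamma$. If $x$ and $y$ lie in the same member of $\A$, then $\gamma$ stays near that member. We assume from now on that they do not.

We first reduce to the case where both endpoints are near $O$. Suppose $x\in A$ with $A\in\A$. Then $y$ lies in $O$ or in another member of $\A$, so $\pi_A(y)$ is near $O$ by Lemma~\ref{lem:Projections}. By Theorem~\ref{thm:Facts}(2), some point $x'$ of $\gamma$ is near $\pi_A(y)$. The subpath from $x$ to $x'$ stays near $A$, since $A$ is Morse. Discarding it, we may assume that $x$ is near $O$.

Now suppose $y\in B$ with $B\in\A$. Then $\pi_B(x)$ is near $O$, by Lemma~\ref{lem:Projections} and the Lipschitz property. So a terminal subpath of $\gamma$ can be discarded in the same way.

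We can now apply Lemma~\ref{lem:Subpaths}. Consider one of the subpaths it provides. If its endpoints are within $D$ of each other, it stays near $O$. If they lie in $\nbd{C}{D}$ with $C\in\A$, it stays near $C$.

In the remaining case the endpoints lie in $\nbd{O}{D}\cap\nbd{C}{D}$ with $\Stab_H(C)$ finite. By Lemma~\ref{lem:Pigeonhole}, such intersections are compact and the nonempty ones fall into finitely many $H$--orbits. Their diameters are therefore uniformly bounded, and the subpath again stays near $O$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Relative}]
Suppose first that $H$ has a convex core $Y$. Then $H$ is finitely generated and undistorted, so it is relatively quasiconvex. Given $C=gC_i$, choose $r$ so that $\nbd{Y}{r}\cap\nbd{C}{r}$ is nonempty. This set is closed and convex, and $H\cap gP_ig^{-1}$ acts on it cocompactly by Lemma~\ref{lem:Pigeonhole}. (This is Swenson's argument for intersections \cite{Swe99}.)

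Conversely, assume conditions (1) and~(2). By Proposition~\ref{prop:Saturation} and Corollary~\ref{cor:MorseHull}, the $H$--invariant set $Y=\conv(S)$ lies in $\nbd{S}{R}$ for some $R$. Put $R_1=2R+D_1$, and define
\[
   Y_0=Y\cap\nbd{O}{R_1},\qquad V_A=Y\cap\nbd{A}{R}\quad\text{for } A\in\A.
\]
The sets $V_A$ are closed and convex, and they form a locally finite family. Together with $Y_0$ they cover $Y$.

Suppose $x\in V_A\cap V_B$ with $A\neq B$. Then $x$ is within $R$ of $\pi_A(x)$, which is within $R$ of $\pi_A(B)$. So $x\in Y_0$ by Lemma~\ref{lem:Projections}. Proposition~\ref{prop:Cutting} now shows that
\[
   Y'=Y_0\cup\bigcup_{A\in\A}K_A, \qquad\text{where } K_A=\conv(V_A\cap Y_0),
\]
is closed and convex. It is $H$--invariant and contains $O$.

It remains to check cocompactness. The group $H$ acts cocompactly on $Y_0$. By Lemma~\ref{lem:Pigeonhole}, the group $\Stab_H(A)$ acts cocompactly on the wall $V_A\cap Y_0$. This group is convex by condition~(2), so it acts cocompactly on $K_A$ by Lemma~\ref{lem:HullCocompact}. Since $\A$ has finitely many $H$--orbits, $H$ acts cocompactly on $Y'$.
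\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:IsolatedFlats}]
By Hruska--Kleiner \cite{HK05}, a $\CAT(0)$ group has isolated flats if and only if it is hyperbolic relative to virtually abelian subgroups. Subgroups of such peripheral subgroups are finitely generated and virtually abelian, so they are convex by the Flat Torus Theorem \cite[II.7.2]{BH99}. Thus condition~(2) of Theorem~\ref{thm:Relative} always holds.

An undistorted subgroup $H$ satisfies condition~(1) by Theorem~\ref{thm:Facts}(4), so it is convex. The converse is the \v{S}varc--Milnor lemma. Finally, $H$ is hyperbolic relative to virtually abelian subgroups by Theorem~\ref{thm:Facts}(4). Therefore its convex core has isolated flats.
\end{proof}

\end{document}
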